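\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\ee}{{\bf e}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\TT}{{\mathbb{T}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\op}{\operatorname}
\newcommand{\Sat}{{\op{Sat}}}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\Sing}{\op{Sing}}
\newcommand{\codim}{\op{codim}}
\newcommand{\exc}{\op{exc}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[Points of high multiplicity on theta divisors]{Degenerations of arbitrary torus rank, and the loci of theta divisors with points of high multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

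\begin{abstract}
We determine the dimension of the locus of points of multiplicity at least $k$ on the theta divisors of complex principally polarized abelian varieties of dimension $g$. For $2\le k\le g$ its codimension in the universal family is $(k-1)g-k(k-3)/2$. The cases $k=3,4$ prove four conjectures of Grushevsky and Salvati Manni. In particular, the theorem of Grushevsky and Hulek on triple points of order two in genus at most five extends to arbitrary points, genera and multiplicities. The proof is by degeneration, with no restriction on the torus rank. For each $k\ge5$, finitely many genera require the recent multiplicity bound of Kr\"amer, Meng, Popa and Schreieder.
\end{abstract}
\maketitle

\section{Introduction}
The theta divisor of a general principally polarized abelian variety (ppav) is smooth. Many geometrically meaningful subvarieties of the moduli space $\calA_g$ arise by asking it to be singular in a prescribed way, the best known being the loci of Jacobians and of intermediate Jacobians of cubic threefolds. Such loci tend to be defined by far more equations than their codimension, so that even their dimension is hard to find. In this paper we find it for the loci defined by multiplicity.

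For a complex ppav $(A,\Theta)$, let $\Sing_k\Theta$ be the set of points at which $\Theta$ has multiplicity at least $k$. Denoting the universal family by $\calX_g\to\calA_g$, we set, as in \cite{survey},
$$
\begin{aligned}
 T_k^{(g)}&:=\{(A,\Theta,x)\mid x\in\Sing_k\Theta\}\subset\calX_g,\\
 F_{k,j}^{(g)}&:=\{(A,\Theta)\mid \dim\Sing_k\Theta\ge j\}\subset\calA_g.
\end{aligned}
$$
The dimension of a reducible locus always means the largest dimension of a component.

For $k=2$ the loci $F_{2,j}^{(g)}$ are those of Andreotti and Mayer \cite{anma}, and by the work of Mumford \cite{mumford} and Debarre \cite{debarre} the codimension of $T_2^{(g)}$ is $g+1$. For $k=3$ Ciliberto and van der Geer \cite[Thm.~8.6]{civdg} obtained the bound $\codim F_{3,j}^{(g)}\ge j+3$. Grushevsky and Salvati Manni \cite[Conjectures 1--4]{grsm} predicted that the correct bound is $j+g$, that $T_3^{(g)}$ has codimension $2g$, and that an even two-torsion point of multiplicity at least four occurs in codimension $2g-2$.

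Most of the subsequent work concerns the sublocus $I^{(g)}\subset F_{3,0}^{(g)}$, where the theta divisor is singular at an odd two-torsion point. It is more accessible, being locally given by only $g$ equations. Grushevsky and Hulek \cite[Thm.~1.2]{grhu} proved that $I^{(g)}$ has pure codimension $g$ for $3\le g\le5$, by examining the semi-abelic varieties over the boundary strata of small codimension one type at a time. This statement also follows from the results of Casalaina-Martin and Friedman \cite{cmfr,cm}. In higher genus, the expected codimension of $I^{(g)}$ was obtained in \cite{grsm} assuming that, in every genus, all components have degenerations of torus rank one, and in \cite{grsmdiag} for the components containing the products of elliptic curves.

Our main result covers all genera, all multiplicities, and points that need not be torsion.

\begin{thm}\label{theo:main}
For $2\le k\le g$ we have
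$$
 \codim_{\calX_g}T_k^{(g)}=(k-1)g-\frac{k(k-3)}2 .
$$
\end{thm}

\begin{thm}\label{theo:moduli}
For $2\le k\le g$ and $0\le j\le g-k$ we have
$$
 \codim_{\calA_g}F_{k,j}^{(g)}\ge(k-2)g-\frac{k(k-3)}2+j ,
$$
with equality for $j=0$ and $j=g-k$. For $j=0$ equality still holds if the point of multiplicity at least $k$ is required to be a two-torsion point.
\end{thm}

One ingredient of the proofs is very recent: the bound $(g+1)/2$ for the multiplicities of an irreducible theta divisor, for which we refer to the preprint \cite{kmps} (see theorem \ref{theo:clifford} below). We therefore keep track of its use. {\it It is not needed for $k\le4$, nor for any fixed $k$ once $g$ is sufficiently large.} In particular the following corollary, which comprises the four conjectures of \cite{grsm}, is independent of it.

\begin{cor}\label{cor:conj}
For every $g\ge3$ the locus $T_3^{(g)}$ has codimension $2g$ in $\calX_g$. In $\calA_g$, the locus $F_{3,j}^{(g)}$ has codimension at least $g+j$, the locus $F_{3,0}^{(g)}$ has codimension $g$, and $I^{(g)}$ has pure codimension $g$. For every $g\ge4$ the ppav whose theta divisor has multiplicity at least four at an even two-torsion point form a locus of codimension $2g-2$.
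\end{cor}

As in \cite{mumford,civdg,grsm,grhu}, we estimate the dimension of a locus by intersecting its closure with the boundary of a toroidal compactification. The core of the paper is an estimate, proposition \ref{prop:key}, that is valid for every torus rank and requires no classification of semi-abelic varieties. Its only hypothesis is that the abelian part of the degeneration has dimension at least $k-1$. We obtain such degenerations from the results of Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{gmst} on complete subvarieties of $\calA_g$. These take over the role played in \cite{grhu} by the theorem of Keel and Sadun \cite{kesa}.

\section{Theta functions and their multiplicity loci}\label{sec:theta}
We write $\ee(x):=\exp(2\pi ix)$, and $M[n]:=n^tMn$ for a symmetric matrix $M$. For $\tau$ in the Siegel space $\calH_g$ and $\zeta\in\CC^g$, let
$$
 \theta(\tau,\zeta):=\sum_{n\in\ZZ^g}\ee(\tau[n]/2+n^t\zeta).
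$$
Let $\Gamma_g(8)\subset\Sp(2g,\ZZ)$ be the principal congruence subgroup of level $8$. The zero locus of $\theta$ descends to a divisor on the universal family
$$
 \calX_g(8):=(\calH_g\times\CC^g)/(\Gamma_g(8)\ltimes\ZZ^{2g})
$$
over $\calA_g(8):=\calH_g/\Gamma_g(8)$. Finite covers do not affect dimensions, and from now on we regard $T_k^{(g)}$ as a closed subvariety of $\calX_g(8)$. It is convenient to allow $k\le0$, in which case $\Sing_k\Theta=A$ and $T_k^{(g)}=\calX_g(8)$.

We need two results on an individual theta divisor. In the first, part (1) is due to Koll\'ar \cite[Ch.~17]{kollar}, and part (2) to Ein and Lazarsfeld \cite[Cor.~2]{eila}, following Smith and Varley \cite{smva} for $k=g$.

\begin{thm}\label{theo:kel}
Let $(A,\Theta)$ be a ppav of dimension $g$.
\begin{enumerate}
\item The set $\Sing_k\Theta$ has dimension at most $g-k$, and is empty for $k>g$.
\item If $2\le k\le g$ and $\dim\Sing_k\Theta=g-k$, then $(A,\Theta)$ is a product of $k$ ppav of positive dimension.
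\end{enumerate}
\end{thm}

The second was long conjectured. Casalaina-Martin \cite{cm} proved it for $g\le5$, and for the general case we rely on Kr\"amer, Meng, Popa and Schreieder \cite{kmps}.

\begin{thm}\label{theo:clifford}
The theta divisor of an indecomposable ppav of dimension $g$ has multiplicity at most $(g+1)/2$ at every point.
\end{thm}

For integers $k\le g$ we put
$$
 d(g,k):=k+\frac{(g-k)(g-k+5)}2 .
$$
Since $\dim\calX_g=g(g+3)/2$, theorem \ref{theo:main} says that $\dim T_k^{(g)}=d(g,k)$. By a {\it family} we mean an irreducible closed subvariety $Z\subset T_k^{(g)}$, with $g$ and $k$ specified, and we define its {\it excess} to be
$$
 \exc Z:=\dim Z-d(g,k).
$$
Our aim is to show that the excess is never positive. This is clear for $k\le1$, because $d(g,1)=\dim\calX_g-1$ and $d(g,k-1)-d(g,k)=g-k+2>0$. We call a family {\it decomposable} or {\it indecomposable} according to the ppav at its general point.

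\begin{lm}\label{lem:product}
Let $Z\subset T_k^{(g)}$ be a decomposable family, with $k\ge0$. Then there are families $Z_i\subset T_{k_i}^{(g_i)}$, $i=1,2$, with $g_i>0$, $0\le k_i\le g_i$, $g_1+g_2=g$ and $k_1+k_2=k$, such that $Z$ lies over the image of $\calA_{g_1}\times\calA_{g_2}$ and
$$
 \exc Z\le\exc Z_1+\exc Z_2-(g_1-k_1)(g_2-k_2).
$$
\end{lm}
\begin{proof}
Being irreducible, $Z$ lies over the image of a single $\calA_{g_1}\times\calA_{g_2}$. On a product the multiplicities of the two theta divisors add up, and the $i$-th of them is at most $g_i$. Hence $\dim Z\le\dim T_{k_1}^{(g_1)}+\dim T_{k_2}^{(g_2)}$ for some $k_1,k_2$ as in the statement. Take $Z_i$ to be a component of largest dimension, and use the identity
$$
 d(g,k)=d(g_1,k_1)+d(g_2,k_2)+(g_1-k_1)(g_2-k_2).
$$
\end{proof}

\section{Outline of the argument}\label{sec:outline}
To study degenerations of torus rank $r$, with abelian part of dimension $h=g-r$, we write
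$$
 \tau=\begin{pmatrix}\omega&b^t\\ b&\tau'\end{pmatrix},\qquad \zeta=(u,z)\in\CC^r\times\CC^h,
$$
where $\tau'\in\calH_h$ and $b$ is an $h\times r$ matrix. Then
\begin{equation}\label{FJ}
 \theta(\tau,\zeta)=\sum_{n\in\ZZ^r}\chi_n\,\theta(\tau',z+bn),\qquad \chi_n:=\ee(\omega[n]/2+n^tu).
\end{equation}
If the imaginary part of $(\omega,u)$ tends to infinity in the direction $(Q,\xi)$, the size of $\chi_n$ is governed by the quadratic function
\begin{equation}\label{w}
 w(n)=Q[n]/2+\xi^tn.
\end{equation}
The boundary strata of a toroidal compactification of $\calX_g(8)$ correspond to cones $\sigma$ of such functions. If the closure of a family $Z$ meets the stratum of $\sigma$ in $Y$, then $\dim Z\le\dim\sigma+\dim Y$. We bound the right-hand side by means of two observations.

First, differentiating (\ref{FJ}) in $u$ multiplies its $n$-th term by a polynomial $P(n)$ of our choice. If a single term $\nu$ then dominates, the point $z+b\nu$ has multiplicity at least $k-\deg P$ on the theta divisor of the abelian part.

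Second, a tie $w(n)=w(n')$ forces us to use a polynomial of higher degree, but it brings two gains. It is a linear condition on $\sigma$. Moreover, if the stratum is as deep as possible, then $Y$ is proper over $\calA_h(8)$, and we will see that on $Y$ the point $z+bn$ determines $z+bn'$ up to finitely many choices. The passage to a deepest stratum is a device familiar from tropical compactifications \cite{tevelev}.

As an illustration, let $r=1$. Up to symmetry, $w$ has its minimum on $\RR$ at a point $c\in[0,1/2]$. Assuming the theorem in genus $g-1$, and using theorem \ref{theo:kel}(1), we are led to the following estimates.
\begin{center}\small
\begin{tabular}{|c|c|c|c|}
\hline
$c$&$\dim\sigma$&Conditions on $Y$&Bound for $\dim Y$\\
\hline
$0$&$1$&$z\in\Sing_k$, $z+b\in\Sing_{k-2}$&$d(g-1,k)+g-k+1$\\
$(0,1/2)$&$\le2$&$z\in\Sing_k$, $z+b\in\Sing_{k-1}$&$d(g-1,k)+g-k$\\
$1/2$&$1$&$z\in\Sing_{k-1}$, finitely many $b$&$d(g-1,k-1)$\\
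\hline
\end{tabular}
\end{center}
In each row the two bounds add up to exactly $d(g,k)$. The next two sections show that this balance persists in every torus rank.

\section{The combinatorics of the dominant terms}\label{sec:lattice}
Let $C_r$ be the cone of functions (\ref{w}) for which $Q$ is positive semi-definite with rational kernel, and $\xi$ is orthogonal to this kernel. We call $w$ {\it definite} if $Q$ is positive definite. By the dimension of a finite subset of $\RR^r$ we mean that of its affine span.

To a definite $w$ we associate finite sets $\Delta_0,\ldots,\Delta_p\subset\ZZ^r$ and affine subspaces
$$
 \emptyset=W_{-1}\subsetneq W_0\subsetneq\dots\subsetneq W_p=\RR^r .
$$
Here $\Delta_i$ is the set of points at which $w$ attains its minimum on $\ZZ^r\setminus W_{i-1}$, and $W_i$ is the affine span of $W_{i-1}\cup\Delta_i$. Thus $\Delta_0$ is the vertex set of a Delaunay cell, as in the theory of degenerating abelian varieties \cite{alna}, and the other $\Delta_i$ record the terms of (\ref{FJ}) that dominate after differentiation. Since $w$ is strictly convex,
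\begin{equation}\label{between}
 \text{a lattice point strictly between two points of $\Delta_i$ lies in $W_{i-1}$.}
\end{equation}
For $i=0$ this gives Voronoi's observation that the points of $\Delta_0$ are distinct modulo $2$.

\begin{lm}\label{lem:finite}
For any rational polyhedral cone $\sigma\subset C_r$ there is a finite set $\Omega\subset\ZZ^r$ containing the sets $\Delta_i$ of all definite $w\in\sigma$. Consequently these sets depend only on the signs of $w(n)-w(n')$ for $n,n'\in\Omega$.
\end{lm}
\begin{proof}
Let $n\in\Delta_i$ and $v\in\ZZ^r$. The points $n+v$ and $n+2v$ cannot both lie in $W_{i-1}$, as $n$ does not. Hence $w(n+v)\ge w(n)$ or $w(n+2v)\ge w(n)$, and either inequality implies $v^t(Qn+\xi)\ge-Q[v]$. Taking for $\pm v$ the basis vectors, we get $|(Qn+\xi)_j|\le Q_{jj}$ for all $j$.

By reduction theory \cite[Ch.~II]{amrt}, the definite forms $Q$ occurring in $\sigma$ lie in finitely many $\op{GL}(r,\ZZ)$-translates of Minkowski's fundamental domain. Treating these one at a time and changing the basis, we may assume that $Q$ is Minkowski reduced. On each generator of $\sigma$ the equality $Q_{jj}=0$ implies $\xi_j=0$, so that $|\xi_j|\le cQ_{jj}$ on all of $\sigma$, for some constant $c$. The matrix $(Q_{jl}/Q_{jj})$ therefore maps $n$ to a vector with entries of absolute value at most $c+1$. For a reduced form the entries of this matrix are at most $1$ in absolute value, and its determinant $\det Q/\prod Q_{jj}$ is bounded below by a positive constant depending only on $r$. Thus its inverse is bounded, and so is $n$.

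The last assertion follows by induction on $i$, as $\Delta_i$ is the set of minima of $w$ on $\Omega\setminus W_{i-1}$.
\end{proof}

We now count the ties. Restrict to $\Delta_i$ the real polynomials of degree at most $2$ that vanish on $W_{i-1}$, and let $t_i$ be the dimension of their image in $\RR^{\Delta_i}/\RR$, the space of functions on $\Delta_i$ modulo constants.

\begin{lm}\label{lem:ties}
The functions of the form {\rm(\ref{w})} that are constant on each of the sets $\Delta_0,\dots,\Delta_p$ form a vector space of dimension at most $r(r+3)/2-\sum_{i=0}^pt_i$.
\end{lm}
\begin{proof}
Polynomials of degree at most $2$, modulo constants, form a space of dimension $r(r+3)/2$. A polynomial vanishing on $W_{i-1}$ vanishes on $\Delta_0,\dots,\Delta_{i-1}$, so the restriction map from this space to $\bigoplus_i\RR^{\Delta_i}/\RR$ has rank at least $\sum t_i$.
\end{proof}

We say that a polynomial {\it isolates} a point of a set if it is non-zero at that point and vanishes on the rest of the set. The next two lemmas bound the degree of an isolating polynomial in terms of the number of ties.

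\begin{lm}\label{lem:first}
Let $\Delta\subset\ZZ^r$ be a non-empty set whose points are distinct modulo $2$. There is an integer $0\le s\le\dim\Delta$ such that every point of $\Delta$ is isolated by a polynomial of degree at most $s$, and such that the polynomials of degree at most $2$ span a subspace of $\RR^\Delta/\RR$ of dimension at least $s(s+1)/2$.
\end{lm}
\begin{proof}
Consider the ideal in $\FF_2[y_1,\dots,y_r]$ of the reduction of $\Delta$, and its standard monomials for some monomial order. They are square-free, since the ideal contains all $y_j^2+y_j$, and every divisor of a standard monomial is standard. The square matrix of their values on $\Delta$ has odd determinant, so they form a basis of $\RR^\Delta$.

Let $s$ be the largest degree of a standard monomial. Then every function on $\Delta$ is given by a polynomial of degree at most $s$. A standard monomial of degree $s$ has among its divisors the constant $1$, $s$ linear monomials and $\binom s2$ quadratic ones. These are linearly independent on $\Delta$, which gives the two remaining assertions.
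\end{proof}

For $i\ge1$ we view $\RR^r/W_{i-1}$ as a vector space, whose origin is the image of $W_{i-1}$.

\begin{lm}\label{lem:later}
Let $i\ge1$, and suppose that some quadratic form on $\RR^r/W_{i-1}$ takes a constant non-zero value on $\Delta_i$. Then there is a polynomial of degree at most $t_i+1$ that vanishes on $W_{i-1}$ and isolates a point of $\Delta_i$.
\end{lm}
\begin{proof}
Write $W=W_{i-1}$, $\Delta=\Delta_i$, $t=t_i$ and $\delta=\dim\Delta$. Denote by $\bar n\ne0$ the image of $n\in\Delta$ in $\RR^r/W$. By the hypothesis, proportional images are equal or opposite. Choose a linear form $\ell$ on $\RR^r/W$ with no zeros on $\Delta$. It suffices to isolate a point of $\Delta$ by a polynomial of degree at most $t$, since we can then multiply by $\ell$. Let $L\subset\RR^\Delta$ be the space of restrictions of affine functions. It has dimension $\delta+1$, and considering $\ell L$ we see that $t\ge\delta$.

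Suppose that $n$ and $n'=n+2v$ are distinct points of $\Delta$, with $v\in\ZZ^r$. By (\ref{between}) we have $n+v\in W$, so $\bar n'=-\bar n$. Moreover $v\notin2\ZZ^r$, since otherwise $n+v/2$, and with it $n$, would lie in $W$. It follows that a class modulo $2$ contains at most two points of $\Delta$, and that points with the same image are distinct modulo $2$. We deduce two facts.

\smallskip\noindent
(a) {\it If the points of a non-empty subset $\Delta'\subset\Delta$ have proportional images, then some point of $\Delta'$ is isolated in $\Delta'$ by a polynomial of degree at most $\dim\Delta'$.}

Indeed, the images lie in a set $\{\bar n,-\bar n\}$. If only one of these occurs, lemma \ref{lem:first} applies. If both occur, the part of $\Delta'$ over $\bar n$ has dimension less than $\dim\Delta'$. We apply lemma \ref{lem:first} to this part and multiply by $\ell+\ell(\bar n)$.

\smallskip\noindent
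(b) {\it Every point of $\Delta$ is isolated by a polynomial of degree at most $\delta+2$.}

To see this, identify the set of lattice points in the affine span of $\Delta$ with $\ZZ^\delta$. In each class $c\in\FF_2^\delta$ meeting $\Delta$ choose a point $n_c\in\Delta$, and consider the functional $R\mapsto R(n_c)$ on $\ZZ[y_1,\dots,y_\delta]$. If the class contains a second point $n_c+2v_c$, consider also
$$
 R\mapsto\tfrac12\bigl(R(n_c+2v_c)-R(n_c)\bigr).
$$
Modulo $2$ these functionals become the value at $c$, and the derivative at $c$ in the non-zero direction $v_c$. Put $e_c=\prod_j(y_j+c_j+1)$. Evaluate the reduced functionals on the polynomials $e_c$ and, for the classes with two points, on $(y_j^2+y_j)e_c$, where $j$ is the index of an odd entry of $v_c$. The resulting square matrix over $\FF_2$ is block triangular, with identity blocks on the diagonal. Hence the values at the points of $\Delta$ are linearly independent functionals on the real polynomials of degree at most $\delta+2$, proving (b).

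\smallskip
We are now done in three cases: by lemma \ref{lem:first} if the points of $\Delta$ are distinct modulo $2$, by (a) if all images are proportional, and by (b) if $t\ge\delta+2$. Assume that none of these holds.

Choose a general linear form $\ell'$ on $\RR^r/W$. The function $\varphi=\ell'/\ell$ on $\Delta$ takes the same value at two points exactly when their images are proportional. It is thus not constant. It is not injective either, since $\Delta$ contains two points congruent modulo $2$. We have
$$
 \dim(L+\varphi L)=\dim(\ell L+\ell'L)\le t+1\le\delta+2,
$$
so $L$ has codimension at most one in $L+\varphi L$. The successive requirements $\varphi f\in L,\ \varphi^2f\in L,\ \dots$ therefore impose at most one linear condition each on $f\in L$. Hence there is an $f\ne0$ with $f,\varphi f,\dots,\varphi^\delta f\in L$.

These $\delta+1$ functions cannot span $L$. If they did, then from $1\in L$ we would see that $f$, and hence every element of $L$, is a function of $\varphi$. This is impossible, since $L$ separates the points of $\Delta$ and $\varphi$ does not. So the functions are linearly dependent, and they span a non-zero subspace of $L$ that is stable under multiplication by $\varphi$. This operator is diagonalizable, and we let $\lambda\in L$ be an eigenvector.

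The support $\Delta'$ of $\lambda$ is contained in a level set $\varphi=c$. Its points therefore have proportional images. They also lie in the hyperplane $\ell'=c\ell$, which does not contain $\Delta$, so $\dim\Delta'\le\delta-1$. Multiplying by $\lambda$ the polynomial given by (a), we isolate a point of $\Delta$ in degree at most $\delta\le t$.
\end{proof}

\section{The multiplicity loci on boundary strata of arbitrary torus rank}\label{sec:boundary}
Recall that the Satake compactification is $\calA_g^\Sat=\calA_g\sqcup\calA_{g-1}\sqcup\dots\sqcup\calA_0$. We say that a family $Z$ {\it degenerates to genus} $h<g$ if the closure of its image in $\calA_g^\Sat$ meets $\calA_h$. This section is devoted to the following estimate.

\begin{prop}\label{prop:key}
Let $k\ge2$, and let $Z\subset T_k^{(g)}$ be a family that degenerates to genus $h\ge k-1$. Then there are an integer $s\ge0$ and a family $Z'\subset T_{k-s}^{(h)}$ with
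$$
 \exc Z\le\exc Z'.
$$
They can be chosen so that the inequality is strict whenever $s=0$, $4\le k\le h$, and $Z'$ is indecomposable.
\end{prop}

\subsection{The boundary strata}
Put $r=g-h$. The group $\Sp(2g,\ZZ)$ permutes transitively the boundary components of $\calA_g(8)^\Sat$ of genus $h$. Each of its elements, followed by the translation by a suitable two-torsion section, acts on $\calX_g(8)$ preserving the theta divisor. We may thus assume that the closure of the image of $Z$ meets the standard boundary component $\calA_h(8)$, for which we use the coordinates of section \ref{sec:outline}.

Let $\overline\calX$ be a smooth toroidal compactification of $\calX_g(8)$, with its proper map to $\calA_g(8)^\Sat$. We recall its structure over $\calA_h(8)$, referring to \cite[Ch.~VI]{fach} and \cite{pink,lan}.

The preimage of $\calA_h(8)$ is a disjoint union of finitely many strata $S_\sigma$. They are indexed by representatives of the orbits of those cones $\sigma\subset C_r$ of the fan whose relative interior consists of definite functions. The codimension of $S_\sigma$ is $\dim\sigma$, and its closure in this preimage is obtained by adding strata of cones of larger dimension.

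Let $\TT=(\Sym_r(\CC)/8\Sym_r(\ZZ))\times(\CC^r/\ZZ^r)$ be the torus with coordinates $(\omega,u)$. The $\chi_n$ are characters of $\TT$, and the pairing of $\chi_n$ with $w\in C_r$ is $w(n)$. Let $\TT_\sigma$ be the affine toric variety of $\sigma$, and $O_\sigma$ its closed orbit. Near $S_\sigma$, the variety $\overline\calX$ is locally isomorphic to
$$
 \TT_\sigma\times\CC^{h\times r}\times\CC^h\times\calH_h,
$$
the last three factors having coordinates $b,z,\tau'$. The stratum is given by requiring the first coordinate to lie in $O_\sigma$.

Finally, $S_\sigma$ is a torus bundle over an abelian scheme over $\calA_h(8)$, and $(b,z)$ gives an isogeny from this abelian scheme to the $(r+1)$-fold fiber power of $\calX_h(8)$. The fiber of $S_\sigma$ over $\tau'$ is the quotient of $O_\sigma\times\CC^{h\times r}\times\CC^h$ by the transformations
\begin{equation}\label{heis}
\begin{aligned}
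 (u,z)&\mapsto(u+b^t\alpha,\ z+\tau'\alpha+\alpha'),\\
 (\omega,b,u)&\mapsto(\omega+a^tb+b^ta+a^t\tau'a,\ b+\tau'a+a',\ u+a^tz),
\end{aligned}
\end{equation}
where $\alpha,\alpha'\in\ZZ^h$ and $a,a'\in8\ZZ^{h\times r}$. In particular, for each $n\in\ZZ^r$ we have a morphism
$$
 x_n:S_\sigma\to\calX_h(8),\qquad x_n:=(\tau',z+bn).
$$

By lemma \ref{lem:finite}, after subdividing the cones by finitely many rational hyperplanes and passing to a smooth refinement, we may assume that {\it the sets $\Delta_i$ are the same for all $w$ in the relative interior of each cone $\sigma$.} Every $w\in\sigma$ is then constant on each $\Delta_i$, and lemma \ref{lem:ties} gives
\begin{equation}\label{dimsigma}
 \dim\sigma\le\frac{r(r+3)}2-\sum_{i=0}^pt_i .
\end{equation}
We denote by $\overline Z$ the closure of $Z$ in $\overline\calX$.

\subsection{Limits of multiple points, and complete curves in a stratum}
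We now make the two observations of section \ref{sec:outline} precise.

\begin{lm}\label{lem:limit}
If a polynomial $P$ vanishes on $W_{i-1}$ and isolates the point $\nu$ of $\Delta_i$, then $x_\nu(\overline Z\cap S_\sigma)\subset T^{(h)}_{k-\deg P}$.
\end{lm}
\begin{proof}
Let $\gamma$ be a multi-index with $|\gamma|<k-\deg P$. By (\ref{FJ}),
$$
 \chi_\nu^{-1}P\Bigl(\frac{\partial_u}{2\pi i}\Bigr)\partial_z^\gamma\theta(\tau,\zeta)
 =\sum_{n\in\ZZ^r}P(n)\,\frac{\chi_n}{\chi_\nu}\,\partial_z^\gamma\theta(\tau',z+bn).
$$
The left-hand side vanishes on the preimage of $Z$, as it involves only derivatives of order less than $k$. If $n\ne\nu$ and $P(n)\ne0$, then $n\notin W_{i-1}\cup\Delta_i$, and so $w(n)>w(\nu)$ on the relative interior of $\sigma$. For such $n$ the character $\chi_n/\chi_\nu$ is regular on $\TT_\sigma$ and vanishes on $O_\sigma$.

The right-hand side is thus a convergent Laurent series without negative powers of the local equations of the boundary, and it extends holomorphically across the boundary. Its restriction to $S_\sigma$ is $P(\nu)\,\partial_z^\gamma\theta(\tau',z+b\nu)$, and by continuity this vanishes on $\overline Z\cap S_\sigma$.
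\end{proof}

\begin{lm}\label{lem:curve}
Let $C$ be an irreducible complete curve in the fiber of $S_\sigma$ over a point $(B,\Theta_B)\in\calA_h(8)$, and put $q(n):=\deg(x_n^*\Theta_B|_C)$.
\begin{enumerate}
\item The function $q$ is constant on each $\Delta_i$. Hence, if $x_n$ is constant on $C$ for one $n\in\Delta_i$, then it is constant for all $n\in\Delta_i$.
\item If $i\ge1$ and $x_n$ is constant on $C$ for all $n\in\Delta_0\cup\dots\cup\Delta_{i-1}$, then $q$ is induced by a quadratic form on $\RR^r/W_{i-1}$.
\end{enumerate}
\end{lm}
\begin{proof}
By the quasi-periodicity of the theta function, the first transformation in (\ref{heis}) multiplies the term $\chi_n\theta(\tau',z+bn)$ by $\ee(-\tau'[\alpha]/2-\alpha^tz)$, and the second leaves it unchanged. Neither factor depends on $n$. If $n,n'\in\Delta_i$, then $w(n)=w(n')$ on $\sigma$, so $\chi_n/\chi_{n'}$ is invertible on $\TT_\sigma$. Therefore
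$$
 \frac{\chi_n}{\chi_{n'}}\cdot\frac{\theta(\tau',z+bn)}{\theta(\tau',z+bn')}
$$
is a meromorphic function on the fiber of $S_\sigma$, with divisor $x_n^*\Theta_B-x_{n'}^*\Theta_B$. The line bundles of these two divisors are then isomorphic, and $q(n)=q(n')$. Since $\Theta_B$ is ample, $q(n)$ vanishes if and only if $x_n$ is constant on $C$. This proves (1).

Let $\tilde C$ be the normalization of $C$. The maps $\tilde C\to B$, modulo constant maps, form the free abelian group $\op{Hom}(\op{Jac}\tilde C,B)$, on which the degree of the pullback of $\Theta_B$ is a quadratic form. The class of $x_n$ in this group is an affine function of $n$. Under the hypothesis of (2), this function vanishes on a set that affinely spans $W_{i-1}$. It is thus induced by a linear map on $\RR^r/W_{i-1}$, and (2) follows.
\end{proof}

\subsection{The dimension count}
\begin{proof}[Proof of proposition \ref{prop:key}]
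Among the strata $S_\sigma$ over $\calA_h(8)$ that meet $\overline Z$, choose one with $\dim\sigma$ maximal. Let $Y$ be an irreducible component of $\overline Z\cap S_\sigma$. As $\overline\calX$ is smooth,
\begin{equation}\label{dimZ}
 \dim Z\le\dim\sigma+\dim Y.
\end{equation}
By the maximality of $\dim\sigma$, the variety $Y$ is closed in the preimage of $\calA_h(8)$, and hence proper over $\calA_h(8)$.

For $0\le i\le p$, let $Y_i$ be the image of $Y$ in a fiber power of $\calX_h(8)$ under the map with components $x_n$, $n\in\Delta_0\cup\dots\cup\Delta_i$. We get surjective maps of irreducible varieties
$$
 Y\to Y_p\to\dots\to Y_1\to Y_0,
$$
all proper over $\calA_h(8)$. The first map is finite. Indeed, the map from $Y$ to the base of the torus bundle $S_\sigma$ is both proper and affine, and the $x_n$ for a set of $n$ that affinely spans $\RR^r$ define a finite map on that base.

Any irreducible complete curve in a fiber of $Y_i\to\calA_h(8)$ is the image of such a curve in $Y$. We can therefore apply lemma \ref{lem:curve} to it.

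\smallskip\noindent{\it The variety $Y_0$.}
Let $s$ be the integer given by lemma \ref{lem:first} for $\Delta_0$, so that
\begin{equation}\label{s}
 t_0\ge\frac{s(s+1)}2,\qquad p\le r-\dim W_0\le r-s.
\end{equation}
Choose $\nu\in\Delta_0$ and put $Z':=x_\nu(Y)$. By lemma \ref{lem:limit} this is a family in $T_{k-s}^{(h)}$. By lemma \ref{lem:curve}(1) the proper map $Y_0\to Z'$ contracts no curve, and so $\dim Y_0=\dim Z'$.

\smallskip\noindent{\it The fibers of $Y_i\to Y_{i-1}$.}
Let $i\ge1$, and let $\Phi_i$ be a general fiber of this map. It is complete, and lies over a single ppav $(B,\Theta_B)$. We claim that
\begin{equation}\label{fiber}
 \dim\Phi_i\le h-k+1+t_i .
\end{equation}
If $\Phi_i$ is finite, this holds because $h\ge k-1$. Otherwise, apply lemma \ref{lem:curve} to a curve in $\Phi_i$. We obtain a quadratic form on $\RR^r/W_{i-1}$ that is constant on $\Delta_i$. The constant is non-zero, since some $x_n$ with $n\in\Delta_i$ varies along the curve. Lemmas \ref{lem:later} and \ref{lem:limit} now give a point $\nu_i\in\Delta_i$ such that
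\begin{equation}\label{into}
 x_{\nu_i}(\Phi_i)\subset\Sing_{k-1-t_i}\Theta_B .
\end{equation}
By lemma \ref{lem:curve}(1), the map $x_{\nu_i}$ is finite on $\Phi_i$. Hence (\ref{fiber}) follows from theorem \ref{theo:kel}(1), which is trivially valid also when $k-1-t_i\le0$.

\smallskip\noindent{\it Conclusion.}
When we combine (\ref{dimZ}), (\ref{dimsigma}) and (\ref{fiber}), the numbers $t_1,\dots,t_p$ cancel. Using (\ref{s}) and $h-k+1\ge0$, we find
\begin{equation}\label{total}
\begin{aligned}
 \dim Z-\dim Z'&\le\frac{r(r+3)}2-t_0+p(h-k+1)\\
 &\le\frac{r(r+3)}2-\frac{s(s+1)}2+(r-s)(h-k+1).
\end{aligned}
\end{equation}
Setting $m=r-s$, both the last expression and $d(g,k)-d(h,k-s)$ are equal to $s+m(g-k)-m(m-5)/2$. Thus $\exc Z\le\exc Z'$.

Finally, suppose that $s=0$, that $4\le k\le h$, and that $Z'$ is indecomposable. If $p<r$, the second inequality in (\ref{total}) is strict. If $p=r$, then $W_1$ is a line, so $\Delta_1$ has at most two points and $t_1\le1$. In this case (\ref{fiber}) is strict for $i=1$. For finite $\Phi_1$ this follows from $h\ge k$, and otherwise from (\ref{into}) and theorem \ref{theo:kel}(2), as $k-1-t_1\ge2$.
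\end{proof}

\section{Degenerations with a large abelian part}\label{sec:exist}
To apply proposition \ref{prop:key} we must exclude families that are complete, or that degenerate only to low genus. We use the following form of the results of \cite{gmst}. Part (1) follows from Theorem B there, and part (2) from the structure theorem for complete subvarieties stated directly after it.

\begin{thm}\label{theo:gmst}
Let $K\subset\calA_g$ be an irreducible complete subvariety.
\begin{enumerate}
\item We have $\dim K\le\max(g-1,g^2/16)$.
\item If $\dim K\ge g$, then $K$ is contained in a Hecke translate of the image of $S\times\calA_{g-g'}$, where $0<g'\le g$ and $S\subset\calA_{g'}$ is a complete special subvariety.
\end{enumerate}
\end{thm}

\begin{lm}\label{lem:boundary}
Let $V\subset\calA_g$ be an irreducible closed subvariety that is not complete. If its boundary in $\calA_g^\Sat$ is contained in $\calA_e^\Sat$, then $\dim V\le g+\dim\calA_e$.
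\end{lm}
\begin{proof}
We use induction on $g$. Suppose that $\dim V>g+\dim\calA_e$, and choose a very general point of $V$. In a projective embedding of $\calA_g^\Sat$, intersect the closure of $V$ with $\dim\calA_e+1$ general hyperplanes through this point. The intersection misses the boundary, so the point lies on an irreducible complete subvariety of dimension at least $g$. It therefore lies on one of the countably many closed subvarieties in theorem \ref{theo:gmst}(2). As the point is very general, that subvariety contains $V$.

Hecke correspondences are finite, and the torus rank of a degeneration is invariant under isogeny. We may thus assume that $V$ is the image of an irreducible closed subvariety of $S\times\calA_{g-g'}$. Since $S$ is complete, the projection $V''$ of this subvariety to $\calA_{g-g'}$ is closed and not complete. A boundary point of $V''$ of genus $h''$ gives a boundary point of $V$ of genus $g'+h''$. Hence $g'\le e$, and the boundary of $V''$ is contained in $\calA_{e-g'}^\Sat$. By induction
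$$
 \dim V\le\dim\calA_{g'}+(g-g')+\dim\calA_{e-g'}\le g+\dim\calA_e,
$$
a contradiction.
\end{proof}

\begin{prop}\label{prop:exist}
Let $k\ge2$ and $g\ge2k-2$. An indecomposable family $Z\subset T_k^{(g)}$ of positive excess degenerates to some genus $h\ge g-k+1\ge k-1$.
\end{prop}
\begin{proof}
Let $V\subset\calA_g$ be the image of $Z$, which is closed. By theorem \ref{theo:kel} the general fiber of $Z\to V$ has dimension at most $g-k-1$. Hence
$$
 \dim V\ge d(g,k)+1-(g-k-1)=g+2+\dim\calA_{g-k}.
$$
Since $g-k\ge g/2-1$, the right-hand side is at least $g+2+g(g-2)/8$, which exceeds both $g-1$ and $g^2/16$. So $V$ is not complete, by theorem \ref{theo:gmst}(1). By lemma \ref{lem:boundary} its boundary is not contained in $\calA_{g-k}^\Sat$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
\begin{proof}[Proof of theorem \ref{theo:main}]
Suppose that there is a family $Z\subset T_k^{(g)}$ of positive excess, and choose one with $g$ minimal. Then $k\ge2$, and by lemma \ref{lem:product} the family is indecomposable. Theorem \ref{theo:clifford} gives
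\begin{equation}\label{range}
 g\ge2k-2 .
\end{equation}
By proposition \ref{prop:exist}, $Z$ degenerates to a genus $h\ge k-1$. Proposition \ref{prop:key} then produces a family of positive excess in genus $h<g$, a contradiction. Thus $\dim T_k^{(g)}\le d(g,k)$.

For the opposite inequality we use the products considered in \cite{grsm},
\begin{equation}\label{example}
 E_1\times\dots\times E_{k-2}\times B .
\end{equation}
Here the $E_i$ are elliptic curves, and $B$ runs through the divisor in $\calA_{g-k+2}$ where an even theta constant vanishes. The theta divisor of $B$ has positive even multiplicity at a two-torsion point, and that of each $E_i$ is an odd two-torsion point. Hence the theta divisor of the product has multiplicity at least $k$ at a two-torsion point of the same parity as $k$. These products form a locus in $\calA_g$ of dimension
$$
 k-2+\dim\calA_{g-k+2}-1=d(g,k),
$$
which completes the proof.
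\end{proof}

\begin{proof}[Proof of theorem \ref{theo:moduli}]
The fibers of $T_k^{(g)}$ over $F_{k,j}^{(g)}$ have dimension at least $j$. Thus $\dim F_{k,j}^{(g)}\le d(g,k)-j$, which is the stated inequality. For $j=0$ it is attained, at a two-torsion point, by the products (\ref{example}). For $j=g-k$ it is attained by the products of $k-1$ elliptic curves with an arbitrary ppav of dimension $g-k+1$, since $k-1+\dim\calA_{g-k+1}=d(g,k)-(g-k)$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:conj}]
Apply the two theorems with $k=3$ and $k=4$, noting the parity of the two-torsion point in (\ref{example}). Only the purity of $I^{(g)}$ needs comment. The multiplicity of the theta divisor at an odd two-torsion point is odd, so $I^{(g)}\subset F_{3,0}^{(g)}$, and every component of $I^{(g)}$ has codimension at least $g$. It also has codimension at most $g$, since $I^{(g)}$ is the image of the zero locus of the $g$ first derivatives of an odd theta function at the origin.
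\end{proof}

It remains to justify what was said in the introduction about the use of theorem \ref{theo:clifford}.

\begin{prop}\label{prop:without}
The bound $\dim T_k^{(g)}\le d(g,k)$ can be proved without the case $g\ge6$ of theorem \ref{theo:clifford} if $k\le4$, and also if $g$ is sufficiently large in terms of $k$.
\end{prop}
\begin{proof}
Neither lemma \ref{lem:product} nor proposition \ref{prop:key} increases the multiplicity, so the proof of theorem \ref{theo:main} can be run among the families with $k\le4$. It used theorem \ref{theo:clifford} only to obtain (\ref{range}). For an indecomposable family, theorem \ref{theo:kel} gives $g\ge k+1$. This implies (\ref{range}) unless $(g,k)=(5,4)$, and that case is excluded by \cite{cm}.

Now fix $k\ge5$, and assume by induction that for smaller multiplicities there is no family of positive excess in large genus. We claim that there is a constant $g_0$ with the following property: if $g\ge g_0$ and $Z\subset T_k^{(g)}$ has positive excess, then there is a family of strictly larger excess in some $T_k^{(g')}$ with $g-3k\le g'<g$.

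Suppose first that $Z$ is decomposable, and apply lemma \ref{lem:product} with $g_1\le g_2$. The codimension of $Z$ in $\calX_g(8)$ is less than $kg$ and at least $g_1g_2\ge g_1g/2$. Hence $g_1<2k$, and $\exc Z_1$ is bounded above in terms of $k$. If $k_1=g_1$, then $\exc Z_1\le0$ by theorem \ref{theo:kel}, and $\exc Z_2\le0$ since $k_2<k$, contradicting $\exc Z>0$. So $k_1<g_1$, and $(g_1-k_1)(g_2-k_2)\ge g-3k$. For large $g$ this gives $\exc Z_2>\exc Z$, and then $k_2=k$ by the inductive hypothesis. Thus $Z_2$ is the required family, and the genus has dropped by less than $2k$.

If $Z$ is indecomposable, propositions \ref{prop:exist} and \ref{prop:key} give a family $Z'\subset T_{k-s}^{(h)}$ with $g-k<h<g$ and $\exc Z'\ge\exc Z$. The inductive hypothesis forces $s=0$. If $Z'$ is indecomposable, the inequality is strict, and otherwise we apply the previous paragraph to $Z'$. This proves the claim.

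Starting from a family of positive excess in genus $g\ge g_0$ and applying the claim repeatedly, we reach a family in genus less than $g_0$ whose excess is at least $(g-g_0)/(3k)$. The excess in genus less than $g_0$ is bounded, and hence so is $g$.
\end{proof}

\end{document}
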